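\documentclass{siamltex}
\usepackage{amsfonts,amsmath,amssymb,stmaryrd}

\def\T{\mathcal{T}}
\def\M{\mathcal{M}}
\def\F{\mathcal{F}}
\def\Sol{\mathcal{S}}
\def\V{\mathbb{V}}
\def\W{\mathbb{W}}
\def\eps{\epsilon}
\def\hmin{\underline{h}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\osc}{osc}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Convergence and instance optimality of maximum-norm adaptive finite element methods for source problems and eigenvalue clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adaptive finite element methods driven by maximum-norm residual estimators have been in use for thirty years, but the optimality theory developed for the energy norm does not apply to them. We prove that they are instance optimal for the Poisson problem and for eigenvalue clusters of the Laplacian. The result holds on every Lipschitz polyhedral domain, for every polynomial degree, and for every parameter in the maximum marking strategy. When the method stops at tolerance $\eps$, its mesh has at most a fixed multiple of the number of elements of any bisection mesh that permits pointwise accuracy $\eps$, and its pointwise error is $O(\eps|\log\eps|)$. In two dimensions this is a statement about the standard algorithm. In three dimensions the meshes are additionally kept mildly graded. For clusters, the multiple is independent of the size, location and separation of the cluster once the initial mesh is fine enough, and optimal rates are obtained from any initial mesh. The proof replaces contraction by a discrete H\"older estimate, which shows that overrefined elements are never marked. It also yields maximum-norm stability of the Ritz projection, up to one logarithm, on mildly graded meshes in nonconvex polyhedra.
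\end{abstract}

\begin{keywords}
maximum norm, eigenvalue problems, a posteriori error estimates, adaptivity, instance optimality
\end{keywords}

\begin{AM} 65N12, 65N15, 65N25, 65N30, 65N50
\end{AM}

\pagestyle{myheadings}
\thispagestyle{plain}

\section{Introduction}\label{sec:intro}

Adaptive finite element methods (AFEM) for elliptic problems are well understood when the error is measured in the energy norm. Much less is known when pointwise accuracy is required. We study this question for two model problems on a bounded, connected Lipschitz polyhedral domain $\Omega\subset\mathbb R^d$, $d=2,3$. Let $a(u,v):=\int_\Omega\nabla u\cdot\nabla v$ and $(u,v):=\int_\Omega uv$. The source problem is: Given $f\in L_\infty(\Omega)$, find $u\in H_0^1(\Omega)$ such that
\begin{equation}\label{source}
a(u,v)=(f,v),\qquad v\in H_0^1(\Omega).
\end{equation}
The eigenvalue problem is: Find $0<\lambda_1<\lambda_2\le\dots$ and $L_2$-orthonormal $u_j\in H_0^1(\Omega)$ such that
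\begin{equation}\label{eigen}
a(u_j,v)=\lambda_j(u_j,v),\qquad v\in H_0^1(\Omega).
\end{equation}
Here the target is the invariant subspace $\W:={\rm span}\{u_j\}_{j\in J}$ of a cluster $J:=\{n+1,\dots,n+N\}$. On a mesh $\T_\ell$ with Lagrange space $\V_\ell$, the Galerkin counterparts of these objects are denoted by $u_\ell$, $(u_{\ell,j},\lambda_{\ell,j})$, and $\W_\ell$.

The meshes are generated by the loop
$$
\textsf{solve}\rightarrow\textsf{estimate}\rightarrow\textsf{mark}\rightarrow\textsf{refine}.
$$
To control the maximum norm, \textsf{estimate} computes indicators $\eta_\ell(T)$ from the $L_\infty$ norms of the residuals and sets $\eta_\ell:=\max_{T\in\T_\ell}\eta_\ell(T)$. Given $0<\theta\le1$, \textsf{mark} selects a nonempty set
\begin{equation}\label{mark}
\M_\ell\subset\{T\in\T_\ell:\ \eta_\ell(T)\ge\theta\eta_\ell\}.
\end{equation}
Methods of this type go back to Eriksson \cite{Eri94} and Nochetto \cite{Noc95}. The estimator is known to be efficient, and reliable up to a logarithm, on general polyhedral domains \cite{Noc95,DDP00,DG12,DK16}. To our knowledge, no convergence rate has been proved for the resulting AFEM.

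In the energy norm, optimal rates for \eqref{source} were established in \cite{BDD04,Ste07,CKNS08}, and Diening and Storn \cite{DS26} recently removed the restriction on the bulk parameter. Instance optimality of a modified maximum strategy in two dimensions is proved in \cite{DKS16}; see \cite{Li26} for rate optimality of maximum marking. For \eqref{eigen}, plain convergence from any initial mesh is shown in \cite{GMZ09}. Optimal rates for multiple and clustered eigenvalues are due to Dai, He, and Zhou \cite{DHZ15} and Gallistl \cite{Gal15}. Bonito and Demlow \cite{BD16} extended the cluster result to arbitrary degree, with a bulk parameter that does not depend on the cluster.

The works closest to ours concern other norms. Demlow and Stevenson \cite{DSt11} proved optimal rates in $L_2$ on convex domains for an AFEM that keeps its meshes mildly graded. We borrow this device in three dimensions. Gantumur \cite{Gan26} proved optimal rates in $W^1_p$ for a sufficiently small bulk parameter. Both analyses use bulk marking and linear convergence, and neither addresses the maximum norm.

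We show that the maximum-norm AFEM is {\it instance optimal} (Theorems \ref{t:source} and \ref{t:cluster}). For the source problem the statement is as follows. Suppose that some bisection mesh $\T_*$ permits $u$ to be approximated within $\eps$ in $L_\infty$, including data oscillation. Then the AFEM reaches $\eta_\ell\le\eps$ with
$$
\#\T_\ell\le C(\#\T_*+\#\T_0),\qquad \|u-u_\ell\|_{L_\infty(\Omega)}\le C\eps|\log\eps|\quad(\eps\to0).
$$
The first constant is independent of $u$ and $\eps$. For $d=2$ the algorithm needs no modification. For clusters the same holds without any oscillation term, with a first constant that is cluster-robust in the sense of \cite{Gal15,BD16}.

The difficulty is that the usual tools are missing. There is no Pythagorean identity, refining the worst element need not reduce $\eta_\ell$, and the Ritz projection is not known to be stable in $L_\infty$ on adaptive meshes. We do not prove a contraction. We show instead that an element $T$ lying inside a much larger element $T_*\in\T_*$ satisfies
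\begin{equation}\label{idea}
\eta_\ell(T)\le C(h_T/h_{T_*})^\beta(\eta_\ell+\eps)
\end{equation}
for some $\beta>0$. While $\eta_\ell>\eps$, such an element cannot be marked. The AFEM is therefore confined to a set of simplices of size comparable to $\#\T_*$, and it must stop there.

Two estimates lead to \eqref{idea}. The first bounds the mean oscillation of the error by $\eta_\ell$ with no logarithm; for earlier uses of BMO in this role see \cite{Dur88,DK16}. The second is a H\"older estimate for finite element functions on highly graded meshes. Its ingredients are classical: superapproximation \cite{DGS11}, Widman's hole filling \cite{Wid71}, and Campanato's iteration, which was applied to finite elements in \cite{Dol99}. Discrete H\"older estimates for linear elements under an angle condition are proved in \cite{DSS21}.

Section \ref{sec:prelims} contains definitions and the known results that we use. In \S\ref{sec:main} we prove \eqref{idea} and deduce optimality. In \S\ref{sec:ritz} the same estimates give stability of the Ritz projection on mildly graded meshes.

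\section{Preliminaries}\label{sec:prelims}

\subsection{Finite element meshes and spaces}

Fix a conforming simplicial mesh $\T_\circ$ of $\Omega$ satisfying the matching condition of \cite{Ste08}. Let $\mathbb T$ be the set of its conforming refinements by newest-vertex bisection. For $\T\in\mathbb T$, let $\V(\T)\subset H_0^1(\Omega)$ be the Lagrange space of fixed degree $r\ge1$. We write $I$ for the nodal interpolant into $\V(\T)$ and $\Pi$ for the Scott--Zhang operator into its piecewise linear subspace \cite{SZ90}.

The notation $A\lesssim B$ means $A\le CB$ with $C$ depending only on $\Omega$, $\T_\circ$, and $r$. We write $\|\cdot\|_D$ for the $L_2(D)$ norm, $\|\cdot\|:=\|\cdot\|_\Omega$, and $\|\cdot\|_\infty:=\|\cdot\|_{L_\infty(\Omega)}$. Functions in $H_0^1(\Omega)$ are extended by zero.

Let $\gen(T)$ be the generation of a simplex $T$, $h_T$ its diameter, and $s_T:=2^{-\gen(T)/d}\simeq h_T$. Two simplices produced by bisection are nested or have disjoint interiors. Any two meshes in $\mathbb T$ have a common refinement in $\mathbb T$ whose cardinality is at most the sum of theirs. Let $\omega_T$ be the union of the elements touching $T$, and $\hmin(\T):=\min_{T\in\T}h_T$. By shape regularity and the Lipschitz property, touching elements have comparable diameters, and there are $c_0,C_0$ such that for $T,T'\in\T$,
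\begin{equation}\label{shape}
\dist(T,T')\le c_0h_{T'}\ \Rightarrow\ T\cap T'\ne\emptyset,\qquad h_{T'}\le C_0\big(h_T+\dist(T,T')\big).
\end{equation}
By \cite[Theorems 5.1 and 5.2]{Ste08}, if $T$ is bisected and conformity is restored, then every simplex $T'$ bisected in the process satisfies
\begin{equation}\label{closure}
\gen(T')\le\gen(T),\qquad\dist(T,T')\lesssim s_{T'}.
\end{equation}

Given $L\ge0$, we call $\T$ {\it $L$-graded} if
\begin{equation}\label{graded}
\dist(T,T')\ge Ls_{T'}\quad\text{for all }T,T'\in\T\text{ with }\gen(T)\ge\gen(T')+2.
\end{equation}
Every mesh is $0$-graded, and uniform refinements of $\T_\circ$ are $L$-graded for all $L$. Throughout we assume that
\begin{equation}\label{standing}
L\ge0\text{ is arbitrary if }d=2,\qquad L\ge L_0\text{ if }d=3,
\end{equation}
where $L_0$ is fixed in Lemma \ref{l:holder} and depends only on $\Omega$, $\T_\circ$, and $r$.

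\subsection{Error estimators and AFEM}

For $v\in\V(\T)$, $f\in L_\infty(\Omega)$, and $T\in\T$, let
$$
\eta(T;v,f):=\max\big\{h_T^2\|f+\Delta v\|_{L_\infty(T)},\ h_T\|\llbracket\nabla v\rrbracket\|_{L_\infty(\partial T\setminus\partial\Omega)}\big\},
$$
where $\llbracket\nabla v\rrbracket$ is the jump of the normal derivative. Set $\eta(\T;v,f):=\max_{T\in\T}\eta(T;v,f)$. For \eqref{source} we take $\eta_\ell(T):=\eta(T;u_\ell,f)$. For \eqref{eigen} we define $A_\ell:\W_\ell\to\W_\ell$ by $A_\ell u_{\ell,j}=\lambda_{\ell,j}u_{\ell,j}$ and take
$$
\eta_\ell(T):=\max\{\eta(T;w,A_\ell w):\ w\in\W_\ell,\ \|w\|=1\}.
$$
This indicator is computable. It is the larger of
$$
h_T^2\Big\|\Big(\sum_{j\in J}|\lambda_{\ell,j}u_{\ell,j}+\Delta u_{\ell,j}|^2\Big)^{1/2}\Big\|_{L_\infty(T)}
\ \text{ and }\ 
h_T\Big\|\Big(\sum_{j\in J}|\llbracket\nabla u_{\ell,j}\rrbracket|^2\Big)^{1/2}\Big\|_{L_\infty(\partial T\setminus\partial\Omega)}.
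$$

The AFEM starts from an $L$-graded mesh $\T_0\in\mathbb T$ and stops as soon as $\eta_\ell\le\eps$. Otherwise it marks according to \eqref{mark}, by a rule that does not depend on $\eps$. Each marked element is bisected, and conformity is restored. Then, as long as some pair $T,T'$ violates \eqref{graded}, $T'$ is bisected and conformity is restored. This loop ends, since by \eqref{closure} it does not increase the largest generation. For $L=0$ it is void, and we have the standard algorithm. We denote the final mesh by $\T_\eps$.

The quality of a mesh $\T\in\mathbb T$ is measured for \eqref{source} by
$$
E_f(\T):=\inf_{v\in\V(\T)}\|u-v\|_\infty+\osc(\T;f),\qquad\osc(\T;f):=\max_{T\in\T}h_T^2\inf_{q\in\mathbb P_r}\|f-q\|_{L_\infty(T)},
$$
and for \eqref{eigen} by
$$
E_J(\T):=\sup_{u\in\W,\ \|u\|=1}\ \inf_{v\in\V(\T)}\|u-v\|_\infty.
$$
Both quantities are nonincreasing under refinement.

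Elementwise integration by parts gives two bounds for the residual of any $v\in\V(\T)$. First, the approximation properties of $\Pi$ in $L_1$ yield, for $\psi\in H_0^1(\Omega)\cap W^2_1(\Omega)$,
\begin{equation}\label{res1}
|(f,\psi-\Pi\psi)-a(v,\psi-\Pi\psi)|\lesssim\eta(\T;v,f)\|\nabla^2\psi\|_{L_1(\Omega)}.
\end{equation}
Second, if $x\in T\in\T$ and $\psi\in H_0^1(\Omega)$ is supported in $\overline{B(x,c_0h_T)}$, then
\begin{equation}\label{res2}
|(f,\psi)-a(v,\psi)|\lesssim h_T^{-1}\eta(\T;v,f)\|\nabla\psi\|_{L_1(\Omega)}.
\end{equation}
Indeed, only elements of $\omega_T$ contribute, $\|\psi\|_{L_1}\lesssim h_T\|\nabla\psi\|_{L_1}$, and the $L_1$ norm of $\psi$ on any face is at most $\|\nabla\psi\|_{L_1}$. We also use the efficiency estimate \cite{Noc95,DK16}: if $u$ solves \eqref{source}, then
\begin{equation}\label{eff}
\eta(\T;v,f)\lesssim\|u-v\|_\infty+\osc(\T;f),\qquad v\in\V(\T).
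\end{equation}
Its proof by bubble functions makes no use of Galerkin orthogonality.

\subsection{Assumptions on the initial mesh}

For \eqref{source} no assumption is needed. For \eqref{eigen} we assume that $\dim\V_0\ge n+N$ and that the cluster is separated, that is, $\lambda_n<\lambda_{n+1}$ and $\lambda_{n+N}<\lambda_{n+N+1}$. Let $H_0:=\max_{T\in\T_0}h_T$ and
\begin{equation}\label{gamma}
\gamma:=\min\big\{\lambda_n^{-1}-\lambda_{n+1}^{-1},\ \lambda_{0,n+N}^{-1}-\lambda_{n+N+1}^{-1}\big\},
\end{equation}
where the first entry is omitted if $n=0$. Theorem \ref{t:cluster} requires only $\gamma>0$, which means $\lambda_{0,n+N}<\lambda_{n+N+1}$. In that case $1\lesssim\lambda_{n+N}\le\gamma^{-1}$. Corollary \ref{c:any} removes this requirement.

\subsection{Mean oscillation and elliptic regularity}

For a ball $B\subset\mathbb R^d$ let
$$
\Phi(v;B):=\min_{c\in\mathbb R}|B|^{-1/2}\|v-c\|_B,\qquad\|v\|_*:=\sup_B\Phi(v;B).
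$$
Since $\Omega$ is bounded and Lipschitz,
\begin{equation}\label{density}
|B(y,\rho)\setminus\Omega|\gtrsim\rho^d\qquad\text{for all }y\notin\Omega,\ \rho>0.
\end{equation}
Hence for $v\in H_0^1(\Omega)$ and any ball $B$ of radius $\rho$ there is a constant $c$, {\it which is zero unless $B\subset\Omega$}, such that
\begin{equation}\label{poincare}
\rho^{-d/2}\|v-c\|_B\lesssim\Phi(v;2B)\lesssim\rho^{1-d/2}\|\nabla v\|_{2B}.
\end{equation}
Comparing means over concentric dyadic balls gives
\begin{equation}\label{log}
\rho^{-d/2}\|v\|_B\lesssim(1+|\log\rho|)\|v\|_*,\qquad\|v\|\lesssim\|v\|_*\le\|v\|_\infty.
\end{equation}

Let $\Sol f$ denote the solution of \eqref{source}, and fix $p:=5/4$. We use the following known results. The first is the $W^2_p$ regularity of polyhedral domains for $p<4/3$ \cite{Gri85,Dau92}. The others are the interior and boundary estimates of De Giorgi \cite[Chapter 8]{GT}. They hold for some $0<\beta_0\le1/2$.
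\begin{itemize}
\item[(R1)] $\|\Sol\varphi\|_{W^2_p(\Omega)}\lesssim\|\varphi\|_{L_p(\Omega)}$.
\item[(R2)] $\|\Sol\varphi\|_{C^{\beta_0}(\overline\Omega)}\lesssim\|\varphi\|$.
\item[(R3)] If $z\in H_0^1(\Omega)$ is harmonic in $B(x,R)\cap\Omega$, then for $\rho\le R$,
$$\Phi(z;B(x,\rho))\lesssim(\rho/R)^{\beta_0}\Phi(z;B(x,R)).$$
\item[(R4)] Let $B$ have radius $\rho$, and let $z\in H^1(B)$ vanish on $B\setminus\Omega$. If $|\int_B\nabla z\cdot\nabla\psi|\le M\|\nabla\psi\|_{L_1}$ for all $\psi\in H_0^1(B\cap\Omega)$, then $\|z\|_{L_\infty(\frac12B)}\lesssim\rho^{-d/2}\|z\|_B+\rho M$.
\end{itemize}

\section{Main results}\label{sec:main}

\subsection{Reliability without a logarithm}

\begin{lemma}[Mean Oscillation Bound]\label{l:bmo}
Let $e\in H_0^1(\Omega)$ satisfy $|a(e,\psi)|\le M\|\nabla^2\psi\|_{L_1(\Omega)}$ for all $\psi\in H_0^1(\Omega)\cap W^2_p(\Omega)$. Then $\|e\|_*\lesssim M$.
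\end{lemma}

\begin{proof}
Fix a center and write $B_R$ for the ball of radius $R$ about it. Let $\varphi$ be supported in $B_\rho$, with $\int_{B_\rho}\varphi=0$ and $\|\varphi\|_{B_\rho}\le\rho^{-d/2}$, and let $z:=\Sol(\varphi|_\Omega)$. Since $(e,\varphi)=a(e,z)$, it suffices by duality to show that $\|\nabla^2z\|_{L_1(\Omega)}\lesssim1$.

For $v\in H_0^1(\Omega)$ we have $|a(z,v)|\lesssim\Phi(v;B_\rho)$. Taking $v=z$ gives $\|\nabla z\|\lesssim\rho^{1-d/2}$. For $R\ge\rho$, define $y\in H_0^1(\Omega)$ by $a(y,v)=\int_{\Omega\setminus B_R}\nabla z\cdot\nabla v$ for all $v\in H_0^1(\Omega)$. Then $y$ is harmonic in $B_R\cap\Omega$ and $\|\nabla y\|\le\|\nabla z\|_{\Omega\setminus B_R}$. By (R3) and Poincar\'e's inequality,
$$
\|\nabla z\|_{\Omega\setminus B_R}^2=a(z,y)\lesssim\Phi(y;B_\rho)\lesssim(\rho/R)^{\beta_0}R^{1-d/2}\|\nabla y\|.
$$
Thus
\begin{equation}\label{zdecay}
\|\nabla z\|_{\Omega\setminus B_R}\lesssim(\rho/R)^{\beta_0}R^{1-d/2}.
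\end{equation}

Next let $B'$ be any ball, with radius $t$. Take a smooth cutoff $\chi$ that equals one on $B'$ and is supported in $2B'$, and take $c$ from \eqref{poincare} for $z$ and $2B'$. Then $\chi(z-c)\in H_0^1(\Omega)$. Applying (R1) to this function and using H\"older's inequality, we get
$$
\|\nabla^2z\|_{L_1(B'\cap\Omega)}\lesssim t^{d-d/p}\|\Delta(\chi(z-c))\|_{L_p(\Omega)}\lesssim t^{d/2}\big(\|\varphi\|_{2B'}+t^{-1}\|\nabla z\|_{4B'}\big).
$$
For $B'=B_{2\rho}$ the right side is $\lesssim1$. For $R=2^k\rho$, $k\ge1$, cover $B_{2R}\setminus B_R$ by boundedly many balls $B'$ of radius $R/8$ centered in this shell. Each $4B'$ avoids $B_{R/2}$, so by \eqref{zdecay} the shell contributes $\lesssim2^{-k\beta_0}$. Summing over $k$ completes the proof.
\end{proof}

\begin{lemma}[Reliability]\label{l:rel}
Let $\T\in\mathbb T$, $f\in L_\infty(\Omega)$, and $u=\Sol f$. Let $u_\T\in\V(\T)$ be the Galerkin solution and $\eta:=\eta(\T;u_\T,f)$. Then
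\begin{equation}\label{rel}
\|u-u_\T\|_*+E_f(\T)\lesssim\eta,\qquad\|u-u_\T\|_\infty\lesssim(1+|\log\hmin(\T)|)\,\eta.
\end{equation}
\end{lemma}

\begin{proof}
Let $e:=u-u_\T$. Galerkin orthogonality, \eqref{res1}, and Lemma \ref{l:bmo} give $\|e\|_*\lesssim\eta$.

Let $x\in T\in\T$ and $B:=B(x,c_0h_T)$, and take $c$ from \eqref{poincare} for $e$ and $B$. By \eqref{res2} and (R4), applied to $e-c$, we have $|e(x)-c|\lesssim\|e\|_*+\eta\lesssim\eta$. Let $m_T$ be the mean of $e$ over a fixed ball of radius $\simeq h_T$ that contains $B$ for every $x\in T$. Then $|c-m_T|\lesssim\|e\|_*$, and so $\|e-m_T\|_{L_\infty(T)}\lesssim\eta$.

Together with \eqref{log}, this proves the second estimate in \eqref{rel}, which is also contained in \cite{DG12,DK16}. It further gives $\|u-(u_\T+Ie)\|_\infty\lesssim\eta$, since $I$ is locally bounded in $L_\infty$ and reproduces constants. Finally, $\osc(\T;f)\le\eta$.
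\end{proof}

\subsection{A discrete H\"older estimate}

\begin{lemma}[Discrete H\"older Estimate]\label{l:holder}
There are $0<\beta\le\beta_0$, $C_1$, and $L_0$, depending only on $\Omega$, $\T_\circ$, and $r$, with the following property. Let $\T$ be $L$-graded, with $L$ as in \eqref{standing}. Let $x\in T\in\T$, $B_\rho:=B(x,\rho)$, and $R\ge C_1h_T$. Let $w\in H_0^1(\Omega)$ be a polynomial of degree at most $r$ on every element that meets $B_R$. Assume that for some $\Gamma\ge0$,
\begin{equation}\label{force}
|a(w,v)|\le\Gamma_\rho\,\rho^{d/2-1}\|\nabla v\|,\qquad\Gamma_\rho:=\Gamma(\rho/R)^{1/2},
\end{equation}
whenever $h_T\le\rho\le R$ and $v\in\V(\T)$ is supported in $\overline{B_\rho}$. Then $\omega_T\subset B_R$ and
\begin{equation}\label{holder}
h_T^{1-d/2}\|\nabla w\|_{\omega_T}\lesssim(h_T/R)^\beta\big(\Phi(w;B_R)+\Gamma\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi(\rho):=\rho^{1-d/2}\|\nabla w\|_{B_\rho}$.

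{\it Step 1: A Caccioppoli inequality.} Let $\rho\ge h_T$ and $K_1:=1+2C_0$. By \eqref{shape}, every element meeting $B_\rho$ lies in $B_{K_1\rho}$. Take a radial function with values in $[0,1]$ and Lipschitz constant at most $1/\rho$ that equals one on $B_{K_1\rho}$ and vanishes outside $B_{2K_1\rho}$. Let $\chi$ be its piecewise linear nodal interpolant. Then $\chi=1$ on every element meeting $B_\rho$, $|\nabla\chi|\lesssim\rho^{-1}$, and $\chi$ is supported in $B_{K\rho}$ for any fixed $K>2K_1^2$. Using \eqref{density}, we fix $K$ so large that $|B(y,K\rho)\setminus\Omega|\ge2|B_\rho|$ for all $y\notin\Omega$.

Suppose that $K\rho\le R$, and let $c$ be a constant that is zero unless $B_{K\rho}\subset\Omega$. Put $y:=w-c$ and $v:=I(\chi^2y)\in\V(\T)$. On an element $T'$ let $m:=\max_{T'}\chi$. There we have $\chi^2y-v=(1-I)((\chi^2-m^2)y)$ and $|\chi^2-m^2|\lesssim mh_{T'}/\rho$. Inverse estimates and the equivalence of norms on polynomials give
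$$
\|\nabla(\chi^2y-v)\|_{T'}\lesssim m\rho^{-1}\|y\|_{T'},\qquad m\|\nabla w\|_{T'}\lesssim\|\chi\nabla w\|_{T'}.
$$
Moreover, $\chi^2y=v$ on elements where $\chi$ is constant. All other elements lie in $Z:=B_{K\rho}\setminus B_\rho$. Therefore $\|\nabla v\|\lesssim\|\chi\nabla w\|+\rho^{-1}\|y\|_Z$, and
\begin{align*}
\|\chi\nabla w\|^2&=a(w,v)+a(w,\chi^2y-v)-2\int_\Omega\chi y\nabla\chi\cdot\nabla w\\
&\lesssim|a(w,v)|+\rho^{-1}\|\chi\nabla w\|\,\|y\|_Z.
\end{align*}
With \eqref{force} and Young's inequality we obtain
\begin{equation}\label{cacc}
\Psi(\rho)\lesssim\rho^{-d/2}\|w-c\|_Z+\Gamma_\rho.
\end{equation}
Choosing $c$ from \eqref{poincare} gives
\begin{equation}\label{cacc2}
\Psi(\rho)\lesssim\Phi(w;B_{2K\rho})+\Gamma_\rho,\qquad h_T\le\rho\le R/(2K).
\end{equation}

In Steps 2 and 3 we find $\tau,q\in(0,1)$ and $C,C_2$ such that
\begin{equation}\label{decay}
\Psi(\tau\rho)\le q\Psi(\rho)+C\Gamma_\rho,\qquad C_2h_T\le\rho\le R.
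\end{equation}

{\it Step 2: The case $d=2$.} Let $h_T\le\rho\le R/(2K)$. If $B_{K\rho}\subset\Omega$, let $c$ be the mean of $w$ over $Z$. Otherwise let $c=0$; by the choice of $K$, $w$ then vanishes on a fixed fraction of $B_{2K\rho}\setminus B_\rho$. In both cases Poincar\'e's inequality on an annulus gives $\rho^{-1}\|w-c\|_Z\lesssim\|\nabla w\|_{B_{2K\rho}\setminus B_\rho}$. Since $\Psi(\rho)=\|\nabla w\|_{B_\rho}$, \eqref{cacc} yields
$$
\Psi(\rho)^2\le C\big(\Psi(2K\rho)^2-\Psi(\rho)^2\big)+C\Gamma_\rho^2.
$$
Moving $C\Psi(\rho)^2$ to the left proves \eqref{decay} with $\tau=1/(2K)$, $q^2=C/(C+1)$, and $C_2=2K$.

{\it Step 3: The case $d=3$.} In this step, hidden constants are independent of $\tau$ and $L_0$. Let $L_0h_T\le\rho\le R$. Every element $T'$ meeting $B_\rho$ satisfies $h_{T'}\lesssim\rho/L_0$. This follows from \eqref{graded} if $\gen(T')\le\gen(T)-2$, and from $h_{T'}\lesssim h_T$ otherwise.

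Now let $\chi$ be a smooth cutoff that equals one on $B_{\rho/4}$ and is supported in $B_{\rho/2}$. Define $\zeta\in H_0^1(\Omega)$ by $a(\zeta,v)=a(w,\chi v)$ for all $v\in H_0^1(\Omega)$. Then $w-\zeta$ is harmonic in $B_{\rho/4}\cap\Omega$.

We bound $\zeta$ by duality. Let $\varphi$ be supported in $B_\rho\cap\Omega$ with $\|\varphi\|=1$, and let $y:=\Sol\varphi$. The embedding $H_0^1\subset L_6$ gives $\|\nabla y\|\lesssim\rho$ and $\|y\|_{B_\rho}\lesssim\rho^2$. With (R1) and H\"older's inequality it follows that
$$
\|\nabla(\chi y)\|\lesssim\rho,\qquad\|\nabla^2(\chi y)\|_{L_p(\Omega)}\lesssim\rho^{3/p-3/2}=\rho^{9/10}.
$$
We have $\|\nabla(\psi-\Pi\psi)\|_{T'}\lesssim h_{T'}^{1/10}\|\nabla^2\psi\|_{L_p(\omega_{T'})}$. Since $p\le2$, summation gives $\|\nabla(\chi y-\Pi(\chi y))\|\lesssim L_0^{-1/10}\rho$. For large $L_0$ the function $\Pi(\chi y)$ is supported in $B_\rho$. We insert these bounds and \eqref{force} into
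$$
(\zeta,\varphi)=a(w,\chi y-\Pi(\chi y))+a(w,\Pi(\chi y))
$$
and obtain
\begin{equation}\label{zeta}
\rho^{-3/2}\|\zeta\|_{B_\rho}\lesssim L_0^{-1/10}\Psi(\rho)+\Gamma_\rho.
\end{equation}
Let $L_0^{-1}\le\tau\le1/(8K)$. Using \eqref{cacc2}, then (R3) for $w-\zeta$, and then Poincar\'e's inequality and \eqref{zeta}, we find
\begin{align*}
\Psi(\tau\rho)&\lesssim\Phi(w-\zeta;B_{2K\tau\rho})+(\tau\rho)^{-3/2}\|\zeta\|_{B_\rho}+\Gamma_\rho\\
&\lesssim\tau^{\beta_0}\Phi(w;B_{\rho/4})+(\tau\rho)^{-3/2}\|\zeta\|_{B_\rho}+\Gamma_\rho\\
&\lesssim\big(\tau^{\beta_0}+\tau^{-3/2}L_0^{-1/10}\big)\Psi(\rho)+\tau^{-3/2}\Gamma_\rho.
\end{align*}
Choosing first $\tau$ small and then $L_0$ large gives \eqref{decay} with $q=1/2$ and $C_2=L_0$.

{\it Step 4: Iteration.} Choose $0<\beta\le\beta_0$ with $\tau^\beta>\max\{q,\tau^{1/2}\}$. Choose $C_3\ge C_2$ so that $\omega_T\subset B_{C_3h_T}$, and set $C_1:=2KC_3$ and $\rho_i:=\tau^iR/(2K)$. By \eqref{cacc2}, $\Psi(\rho_0)\lesssim\Phi(w;B_R)+\Gamma$. Iterating \eqref{decay} gives $\Psi(\rho_i)\lesssim\tau^{i\beta}(\Phi(w;B_R)+\Gamma)$ as long as $\rho_i\ge C_3h_T$. For the last such $i$ we have $\rho_i\simeq h_T$, and \eqref{holder} follows.
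\end{proof}

\subsection{Indicators on overrefined elements}

The next lemma is the precise form of \eqref{idea}. The two meshes in it need not be nested, and $\T_*$ need not be graded.

\begin{lemma}[Overrefined Elements]\label{l:key}
There is $c_1\gtrsim1$ such that the following holds. Let $\T$ be $L$-graded, and let $u_\T\in\V(\T)$ be the Galerkin solution with data $f\in L_\infty(\Omega)$. Let $\T_*\in\mathbb T$, $v_*\in\V(\T_*)$, and $f_*\in L_\infty(\Omega)$. Suppose that $T\in\T$ and $T_*\in\T_*$ satisfy $T\subset T_*$ and $h_T\le c_1h_{T_*}$, and that $(f-f_*)|_T\in\mathbb P_r$. Then for some ball $B$ of radius at most $h_{T_*}$,
$$
\eta(T;u_\T,f)\lesssim\Big(\frac{h_T}{h_{T_*}}\Big)^\beta\Big(\Phi(u_\T-v_*;B)+\eta(\T_*;v_*,f_*)+h_{T_*}^{2-d/2}\|f-f_*\|\Big).
$$
\end{lemma}

\begin{proof}
Let $x\in T$, $R:=c_2h_{T_*}$, $B:=B(x,R)$, and $c_1:=c_2/C_1$, where $c_2\le\min\{1,c_0\}$. By \eqref{shape}, the elements of $\T_*$ that meet $B$ have diameter $\gtrsim h_{T_*}$, while those of $\T$ have diameter at most $2C_0R$. We fix $c_2$ so small that the latter are smaller than the former. Then every element of $\T$ meeting $B$ is contained in an element of $\T_*$, and $w:=u_\T-v_*$ is a polynomial on it.

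Write $g:=f-f_*$ and $\eta_*:=\eta(\T_*;v_*,f_*)$. Let $v\in\V(\T)$ be supported in $\overline{B(x,\rho)}$, $\rho\le R$. Friedrichs' inequality and \eqref{res2} on $\T_*$ give
$$
|a(w,v)|=|(g,v)+(f_*,v)-a(v_*,v)|\lesssim\big(\rho\|g\|+R^{-1}\rho^{d/2}\eta_*\big)\|\nabla v\|.
$$
Since $2-d/2\ge1/2$, \eqref{force} holds with $\Gamma\simeq R^{2-d/2}\|g\|+\eta_*$.

Inside $T_*$ the gradient of $v_*$ has no jumps, so $\eta(T;v_*,f_*)\le(h_T/h_{T_*})\eta_*$. By the triangle inequality and inverse estimates,
$$
\eta(T;u_\T,f)\lesssim h_T^{1-d/2}\|\nabla w\|_{\omega_T}+h_T^{2-d/2}\|g\|+(h_T/h_{T_*})\eta_*.
$$
Lemma \ref{l:holder} bounds the first term, and $\beta\le1/2$ takes care of the other two.
\end{proof}

It remains to count the elements added by \textsf{refine}. The argument is a variant of those in \cite{BDD04,Ste08,DSt11}.

\begin{lemma}[Counting]\label{l:count}
Let $\T_*\in\mathbb T$ be a refinement of $\T_0$, and let $k\ge0$. Suppose that every element marked before step $\ell$ either contains an element of $\T_*$ or lies at most $k$ generations below one. Then
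$$
\#\T_\ell\lesssim2^k(1+L)^d\,\#\T_*,\qquad\max_{T\in\T_\ell}\gen(T)\le\max_{T\in\T_*}\gen(T)+k+1.
$$
\end{lemma}

\begin{proof}
Let $\F$ consist of the elements of $\T_*$, their ancestors, and their descendants down to $k$ generations. This set contains the ancestors of all its members, and $\#\F\le2^{k+2}\#\T_*$. For $b\ge0$, let $\F_b$ be the set of simplices $T$ for which some $F\in\F$ has $\gen(F)=\gen(T)$ and $\dist(T,F)\le bs_T$. Comparing volumes gives $\#\F_b\lesssim(1+b)^d\#\F$.

Choose $C$ so that $h_T\le Cs_T$ for all $T$ and so that \eqref{closure} holds with constant $C$. If $T\in\F_b$ and $\gen(T')\le\gen(T)$, then passing to an ancestor of $F$ shows that
\begin{equation}\label{nbhd}
T'\in\F_{b'},\qquad b':=\big(\dist(T,T')+(b+C)s_T\big)/s_{T'}.
\end{equation}
Fix $b:=(L+3C)/(1-2^{-1/d})$. We claim that every simplex bisected so far belongs to $\F_{b+2C}$. This is true for the ancestors of the elements of $\T_0$.

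If the bisection of some $T\in\F_b$ is requested, then by \eqref{closure} and \eqref{nbhd} all simplices bisected as a result lie in $\F_{b+2C}$. It is thus enough to check that all requests concern members of $\F_b$. Marked elements belong to $\F$. If $T,T'$ violate \eqref{graded}, then the parent of $T$ lies in $\F_{b+2C}$ by induction, and its generation exceeds that of $T'$. By \eqref{nbhd}, $T'\in\F_{b'}$ with $b'\le L+2^{-1/d}(b+3C)\le b$. This proves the claim.

Both assertions follow, because each bisection adds one element.
\end{proof}

\subsection{AFEM optimality}

We can now prove our main results.

\begin{theorem}[Instance Optimality for the Source Problem]\label{t:source}
Let $0<\theta\le1$ and $\eps>0$, and assume \eqref{standing}. The AFEM for \eqref{source} stops after finitely many steps, and
\begin{equation}\label{opt}
\#\T_\eps\lesssim(1+L)^d\theta^{-d/\beta}\Big(\#\T_0+\min\{\#\T:\ \T\in\mathbb T,\ E_f(\T)\le\eps\}\Big).
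\end{equation}
The final Galerkin solution $u_\eps$ satisfies
\begin{equation}\label{err}
E_f(\T_\eps)+\|u-u_\eps\|_*\lesssim\eps,\qquad\|u-u_\eps\|_\infty\lesssim\big(1+|\log\hmin(\T_\eps)|\big)\eps.
\end{equation}
For $\eps\le1$ we have $\hmin(\T_\eps)\ge c\,\eps^{1/\beta}$, where $c>0$ may also depend on $\theta$, $\T_0$, and $\|f\|_\infty$.
\end{theorem}

\begin{proof}
By (R2), a uniform mesh of size $h$ has $E_f\lesssim h^\beta\|f\|_\infty$. So meshes with $E_f\le\eps$ exist. Take any of them, and let $\T_*$ be its smallest common refinement with $\T_0$. Let $v_*\in\V(\T_*)$ be a best approximation of $u$ in $L_\infty$.

Consider a step with $\eta_\ell>\eps$. By \eqref{eff} and Lemma \ref{l:rel},
$$
\eta(\T_*;v_*,f)\lesssim\eps<\eta_\ell,\qquad\|u_\ell-v_*\|_*\le\|u-u_\ell\|_*+\|u-v_*\|_\infty\lesssim\eta_\ell.
$$
Let $T\in\M_\ell$ be contained in $T_*\in\T_*$. Either $h_T>c_1h_{T_*}$, or Lemma \ref{l:key} with $f_*=f$ gives
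$$
\theta\eta_\ell\le\eta_\ell(T)\lesssim(h_T/h_{T_*})^\beta\eta_\ell.
$$
In both cases $h_T\gtrsim\theta^{1/\beta}h_{T_*}$. Hence Lemma \ref{l:count} applies with $2^k\lesssim\theta^{-d/\beta}$ for as long as the AFEM runs. Each step adds an element, so the AFEM stops, and \eqref{opt} holds.

The estimates \eqref{err} are those of Lemma \ref{l:rel}. The bound for $\hmin(\T_\eps)$ follows from the second assertion of Lemma \ref{l:count} if we start from the uniform mesh above.
\end{proof}

\begin{theorem}[Instance Optimality for Eigenvalue Clusters]\label{t:cluster}
Let $0<\theta\le1$ and $0<\eps\le1$. Assume \eqref{standing} and $\gamma>0$, and set $\Xi:=1+H_0^\beta/\gamma$. The AFEM for \eqref{eigen} stops after finitely many steps, and
\begin{equation}\label{optJ}
\#\T_\eps\lesssim(1+L)^d(\Xi/\theta)^{d/\beta}\Big(\#\T_0+\min\{\#\T:\ \T\in\mathbb T,\ E_J(\T)\le\eps\}\Big).
\end{equation}
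There is a linear map $Q$ from the final discrete cluster space $\W_\eps$ to $\W$ with
\begin{equation}\label{errJ}
\|w-Qw\|_\infty\lesssim\big(1+|\log\hmin(\T_\eps)|+\gamma^{-1}\big)\eps\,\|w\|,\qquad w\in\W_\eps.
\end{equation}
If $\eps/\gamma$ is below a constant depending only on $\Omega$, $\T_\circ$, and $r$, then $Q$ is bijective, $\|Q^{-1}\|_{L_2\to L_2}\le2$, and $E_J(\T_\eps)\lesssim\Xi\eps$. Finally, $\hmin(\T_\eps)\ge c\,\eps^{1/\beta}$ with $c>0$ independent of $\eps$.
\end{theorem}

\begin{proof}
{\it Step 1: Reliability.} Let $P$ be the $L_2$ projection onto $\W$; it commutes with $\Sol$. Let $w\in\W_\ell$ with $\|w\|=1$. Then $w$ is the Galerkin solution with data $A_\ell w$, and the corresponding exact solution is $\tilde u:=\Sol A_\ell w$. Lemma \ref{l:rel} and \eqref{log} give
\begin{equation}\label{recon}
\|\tilde u-w\|\lesssim\|\tilde u-w\|_*\lesssim\eta_\ell.
\end{equation}
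The operator $Y:=(1-P)A_\ell:\W_\ell\to\W^\perp$ satisfies
$$
\Sol Y-YA_\ell^{-1}=(1-P)(\Sol A_\ell-1).
$$
By \eqref{recon}, the right side has $L_2$ operator norm $\lesssim\eta_\ell$.

We now argue as in the $\sin\Theta$ theorem \cite{DaK70}. Let $m$ and $t$ be the midpoint and half-length of $[\lambda_{0,n+N}^{-1},\lambda_{n+1}^{-1}]$. By the min-max principle, this interval contains the spectrum of $A_\ell^{-1}$. By \eqref{gamma}, it has distance at least $\gamma$ from the spectrum of $\Sol|_{\W^\perp}$. In the $L_2$ operator norm we thus have $\|(\Sol-m)Y\|\ge(t+\gamma)\|Y\|$ and $\|Y(A_\ell^{-1}-m)\|\le t\|Y\|$. It follows that $\|Y\|\lesssim\eta_\ell/\gamma$.

Define $u:=Qw:=P\tilde u\in\W$ and $f:=PA_\ell w\in\W$, so that $u=\Sol f$. By (R2) and \eqref{recon},
\begin{equation}\label{smooth}
\|\tilde u-u\|_{C^\beta(\overline\Omega)}\lesssim\|A_\ell w-f\|\lesssim\eta_\ell/\gamma,\qquad\|u\|\le1+C\eta_\ell.
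\end{equation}

{\it Step 2: Marked elements.} Let $\T_*$ be a refinement of $\T_0$ with $E_J(\T_*)\le\eps$. Such meshes exist, since by (R2) a uniform mesh of size $h$ has $E_J\lesssim\lambda_{n+N}h^\beta$. Consider a step with $\eta_\ell>\eps$ and a marked element $T\subset T_*\in\T_*$ with $h_T\le c_1h_{T_*}$. Choose $w$ in Step 1 so that $\eta_\ell(T)=\eta(T;w,A_\ell w)$. Let $v_*$ and $f_*$ be the nodal interpolants of $u$ and $f$ on $\T_*$.

Since $\eps\le\min\{1,\eta_\ell\}$, \eqref{smooth} gives $\eps\|u\|\lesssim\eta_\ell$. Also $\|f\|\le\lambda_{n+N}\|u\|\le\gamma^{-1}\|u\|$. Both $u$ and $f$ belong to $\W$, so
$$
\|u-v_*\|_\infty\lesssim\eta_\ell,\qquad\|f-f_*\|_\infty\lesssim\eta_\ell/\gamma.
$$
Combining this with \eqref{eff}, \eqref{recon}, and \eqref{smooth}, we find for every ball $B$ of radius at most $H_0$ that
\begin{align*}
\Phi(w-v_*;B)&\le\|w-\tilde u\|_*+\Phi(\tilde u-u;B)+\|u-v_*\|_\infty\lesssim(1+H_0^\beta/\gamma)\eta_\ell,\\
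\eta(\T_*;v_*,f_*)&\lesssim\|u-v_*\|_\infty+H_0^2\|f-f_*\|_\infty\lesssim(1+H_0^2/\gamma)\eta_\ell,\\
h_{T_*}^{2-d/2}\|A_\ell w-f_*\|&\lesssim H_0^{2-d/2}\eta_\ell/\gamma.
\end{align*}
All three are $\lesssim\Xi\eta_\ell$, and $A_\ell w-f_*$ is a polynomial on $T$. Lemma \ref{l:key} gives $\theta\lesssim(h_T/h_{T_*})^\beta\Xi$. As in Theorem \ref{t:source}, Lemma \ref{l:count} now yields termination, \eqref{optJ}, and the bound for $\hmin(\T_\eps)$.

{\it Step 3: The final error.} Estimate \eqref{errJ} follows from Lemma \ref{l:rel} for $\tilde u-w$ and from \eqref{smooth}. In addition, $\|w-Qw\|\lesssim(\eps/\gamma)\|w\|$ and $\dim\W_\eps=\dim\W$, which gives the statements about $Q^{-1}$. For $\|w\|=1$, Lemma \ref{l:rel} provides an approximation of $\tilde u$ from $\V(\T_\eps)$ with error $\lesssim\eps$ in $L_\infty$. By \eqref{smooth}, $\tilde u-u$ is interpolated with error $\lesssim H_0^\beta\eps/\gamma$. Hence $E_J(\T_\eps)\lesssim\Xi\eps$.
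\end{proof}

The constant in \eqref{optJ} never depends on $N$ or on gaps inside the cluster. If $H_0^\beta\le\gamma$, it does not depend on the cluster at all. The AFEM reaches this regime by itself.

\begin{corollary}[Arbitrary Initial Mesh]\label{c:any}
Assume \eqref{standing}, let the cluster be separated, and let $\dim\V_0\ge n+N$. Then there is $\ell_0$, independent of $\eps$, such that for all sufficiently small $\eps$ the conclusions of Theorem \ref{t:cluster} hold with $\T_{\ell_0}$ in place of $\T_0$ and with $\Xi\le2$.
\end{corollary}

\begin{proof}
Run the AFEM with tolerance zero. A nonzero polynomial cannot satisfy $-\Delta w=\lambda w$ with $\lambda>0$, so $\eta_\ell>0$ for all $\ell$.

For $w\in\W_\ell$ with $\|w\|=1$ we have $\|A_\ell w\|\le\lambda_{0,n+N}$. Estimate \eqref{recon} does not require $\gamma>0$, and together with (R2) it gives $\|w\|_*\lesssim\eta_\ell+\lambda_{0,n+N}$. Apply Lemma \ref{l:key} with $\T_*=\T_0$ and $v_*=f_*=0$. If $\inf_\ell\eta_\ell>0$, it shows that the marked elements have bounded generation. By Lemma \ref{l:count}, $\#\T_\ell$ would then be bounded, which is impossible. Hence $\eta_\ell\to0$ along a subsequence.

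We continue as in \cite{GMZ09}. Along a further subsequence, $u_{\ell,n+1}$ converges in $L_2$ to some $w$ with $\|w\|=1$, and $\lambda_{\ell,n+1}\to\lambda>0$. By \eqref{recon}, $w=\lambda\Sol w$. If some element were never bisected, $w$ would be a polynomial on it and would therefore vanish there. This is impossible, since $w$ is analytic in the connected set $\Omega$.

Thus $\max_{T\in\T_\ell}h_T\to0$ and $\lambda_{\ell,n+N}\to\lambda_{n+N}$. For some $\ell_0$, the quantities $H_0$ and $\gamma$ formed with $\T_{\ell_0}$ satisfy $H_0^\beta\le\gamma$. If $\eps<\min_{\ell<\ell_0}\eta_\ell$, the run with tolerance $\eps$ passes through $\T_{\ell_0}$, and Theorem \ref{t:cluster} applies from there.
\end{proof}

\begin{corollary}[Optimal Rates]\label{c:rates}
Let $E=E_f$ or $E=E_J$, in the setting of Theorem \ref{t:source} or Corollary \ref{c:any}, respectively. Suppose that for some $\sigma>0$,
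$$
\min\{E(\T):\ \T\in\mathbb T,\ \#\T\le m\}=O(m^{-\sigma}).
$$
Then as $\eps\to0$, the final estimator is $O((\#\T_\eps)^{-\sigma})$, and the maximum-norm error in \eqref{err} or \eqref{errJ} is $O\big((\#\T_\eps)^{-\sigma}\log(1+\#\T_\eps)\big)$.
\end{corollary}

\begin{proof}
By \eqref{opt} or \eqref{optJ}, $\#\T_\eps=O(\eps^{-1/\sigma})$. The error is $O(\eps|\log\eps|)$, and $t|\log t|$ is increasing for small $t$.
\end{proof}

\begin{remark}[Eigenfunctions on polygons]
{\rm If $d=2$, Corollary \ref{c:rates} applies to every separated cluster with the full rate $\sigma=(r+1)/2$. Let $\varrho$ be the distance to the corners of $\Omega$. By (R2), odd reflection across the edges, and interior estimates, each $u\in\W$ satisfies $|u|\le C\varrho^{\beta_0}$ and $|\nabla^{r+1}u|\le C\varrho^{\beta_0-r-1}$. A mesh with local size $\max\{\eps^{1/(r+1)}\varrho^{1-\beta_0/(r+1)},\eps^{1/\beta_0}\}$ therefore has $E_J=O(\eps)$, and it has $O(\eps^{-2/(r+1)})$ elements.}
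\end{remark}

\begin{remark}[Limits of the results]
{\rm The grading condition for $d=3$ is used only in Step 3 of Lemma \ref{l:holder}. We do not know whether that lemma, or the theorems, hold in three dimensions with $L=0$. We also do not know whether the logarithm in the pointwise error can be removed; the bounds for $\#\T_\eps$ and for the best approximation error on $\T_\eps$ contain none. Finally, optimality here refers to the number of elements, with exact solution of the discrete problems, and not to computational work.}
\end{remark}

\section{Stability of the Ritz projection}\label{sec:ritz}

Theorem \ref{t:source} describes the first iterate that meets a given tolerance. On graded meshes every iterate is optimal. This follows from a stability result for the Ritz projection $G:H_0^1(\Omega)\to\V(\T)$.

\begin{theorem}[Maximum-Norm Stability]\label{t:ritz}
Let $d=2$ or $3$. There is $L_1$, depending only on $\Omega$, $\T_\circ$, and $r$, such that for every $L_1$-graded mesh $\T$ and every $u\in H_0^1(\Omega)\cap C(\overline\Omega)$,
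$$
\|Gu\|_*+\eta(\T;Gu,0)\lesssim\|u\|_\infty,\qquad\|Gu\|_\infty\lesssim(1+|\log\hmin(\T)|)\|u\|_\infty.
$$
\end{theorem}

\begin{proof}
Hidden constants are independent of $L_1$ until it is fixed. Let $w:=Gu$ and $S:=\max_{T\in\T}h_T^{1-d/2}\|\nabla w\|_{\omega_T}$. By inverse estimates, $\eta(\T;w,0)\lesssim S$.

For $\psi\in H_0^1(\Omega)\cap W^2_p(\Omega)$ write $a(w,\psi)=a(w,\psi-\Pi\psi)+a(u,\Pi\psi)$. The first term is bounded by \eqref{res1}. In the second we integrate by parts on each element. As $\nabla\psi$ has no jumps, the trace inequality gives
$$
|a(u,\Pi\psi)|\le\|u\|_\infty\sum_F\|\llbracket\nabla(\Pi\psi-\psi)\rrbracket\|_{L_1(F)}\lesssim\|u\|_\infty\|\nabla^2\psi\|_{L_1(\Omega)},
$$
where $F$ runs over the interior faces. By Lemma \ref{l:bmo},
\begin{equation}\label{ritz1}
\|w\|_*\lesssim S+\|u\|_\infty.
\end{equation}

Now let $x\in T\in\T$ and $R:=L_1s_T$. We take $L_1$ large enough that \eqref{standing} holds and $R\ge C_1h_T$. By \eqref{graded}, all elements meeting $B(x,R)$ have diameter $\gtrsim h_T$. Let $v\in\V(\T)$ be supported in $\overline{B(x,\rho)}$, $\rho\le R$. Integration by parts and inverse estimates give
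$$
|a(w,v)|=|a(u,v)|\lesssim\|u\|_\infty h_T^{-1}\|\nabla v\|_{L_1(\Omega)}\lesssim\|u\|_\infty h_T^{-1}\rho^{d/2}\|\nabla v\|.
$$
Thus \eqref{force} holds with $\Gamma\simeq L_1\|u\|_\infty$, and Lemma \ref{l:holder} yields
$$
S\lesssim L_1^{-\beta}\big(\|w\|_*+L_1\|u\|_\infty\big).
$$
For $L_1$ large, this and \eqref{ritz1} imply $S+\|w\|_*\lesssim\|u\|_\infty$. The pointwise bound follows from an inverse estimate and \eqref{log}.
\end{proof}

Applying the theorem to $u-v$, $v\in\V(\T)$, gives
$$
\|u-Gu\|_\infty\lesssim(1+|\log\hmin(\T)|)\inf_{v\in\V(\T)}\|u-v\|_\infty.
$$
For quasi-uniform meshes, such estimates are known on polygons \cite{Sch80} and on convex polyhedra \cite{LL21}. Gradient estimates on mildly graded meshes in convex domains are proved in \cite{DLSW12}. We have not found the result in the literature for nonconvex polyhedra. For $r=1$ the logarithm cannot be omitted \cite{Hav84}.

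\begin{corollary}[Optimality of Every Iterate]
Let $L\ge L_1$, and run the AFEM for \eqref{source} with tolerance zero. There is $C\lesssim(1+L)^d\theta^{-d/\beta}$ such that, whenever $\T_*\in\mathbb T$ and $\#\T_\ell>C(\#\T_*+\#\T_0)$,
$$
\eta_\ell\lesssim E_f(\T_*),\qquad\|u-u_\ell\|_\infty\lesssim(1+|\log\hmin(\T_\ell)|)E_f(\T_*).
$$
\end{corollary}

\begin{proof}
For $v\in\V_\ell$ we have $\eta_\ell\le\eta(\T_\ell;v,f)+\eta(\T_\ell;G(u-v),0)$. By \eqref{eff} and Theorem \ref{t:ritz}, $\eta_\ell\lesssim E_f(\T_\ell)$. For any $\eps>E_f(\T_*)$, Theorem \ref{t:source} provides $k<\ell$ with $E_f(\T_k)\lesssim\eps$. Since $E_f(\T_\ell)\le E_f(\T_k)$, the first estimate follows. The second then follows from Lemma \ref{l:rel}.
\end{proof}

\end{document}
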